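# Linear lower bounds for coverings by simplices and $\ell_p$ balls, and the optimal constants in the Frobenius problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aliev and Gruber expressed the optimal lower bound for Frobenius numbers through the lattice covering density of the $n$-simplex. The best known general lower bound for this density was $1+O(1/n)$. We prove that every covering of $\mathbb R^n$ by translates of a simplex has density greater than $(n+1)/e$. We also prove a linear lower bound for the cross-polytope and for the $\ell_p$ ball with any fixed $p<\infty$. These bounds are optimal up to a factor $O(\log n)$. For partial coverings by simplices, we show that random lattices are asymptotically optimal. As consequences, we determine the second term of the Aliev–Gruber constant, determine the optimal constant for the number of non-representable integers up to $o(1)$, and solve the large-diameter degree–diameter problem for abelian Cayley graphs up to a factor $(\log n)^{1+o(1)}$.

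## 1. Introduction

For a locally finite set $P\subset\mathbb R^n$, put
$$\operatorname{dens}P=\liminf_{R\to\infty}\frac{|P\cap[-R,R]^n|}{(2R)^n}.$$
The *translative covering density* $\theta_T(K)$ of a convex body $K$ is the infimum of $\operatorname{vol}K\cdot\operatorname{dens}P$ over all $P$ with $P+K=\mathbb R^n$. Restricting $P$ to lattices gives $\theta_L(K)\ge\theta_T(K)$. Write
$$S_n=\Big\{y\in\mathbb R^n: y_i\ge0,\ \sum y_i\le1\Big\},\qquad B_p^n=\Big\{y\in\mathbb R^n:\sum|y_i|^p\le1\Big\}.$$

Let $N=n+1\ge3$, and let $a_1,\dots,a_N$ be positive integers with greatest common divisor $1$. A *gap* is a positive integer that is not a nonnegative integer combination of the $a_i$. Let $g(a)$ be the largest gap (the Frobenius number), or $-1$ if there is none. Put
$$\mathsf F(a)=g(a)+\sum a_i,\qquad \mathsf G(a)=\#\{\text{gaps}\}+\tfrac12\Big(\sum a_i-1\Big),$$
$$\mu_n=\inf_a\frac{\mathsf F(a)}{(a_1\cdots a_N)^{1/n}},\qquad \nu_n=\inf_a\frac{\mathsf G(a)}{(a_1\cdots a_N)^{1/n}}.$$
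Rödseth [16] proved that $\mu_n^n\ge n!$. The main theorem of Aliev and Gruber [1] gives
$$\mu_n^n=n!\,\theta_L(S_n).\tag{1}$$
This leaves the question of how large $\theta_L(S_n)$ is.

### Previous results

The known exact values beyond dimension one are $\theta_L(S_2)=3/2$ (Fáry [5]) and, recently, $\theta_L(S_3)=125/63$ (Xue [17]). In general dimension, Xue and Zong [18] proved $\theta_L(S_n)\ge1+2^{-3n-7}$. Fu, Xue and Zong [6] improved this to
$$\theta_L(S_n)\ge \frac{n}{n-1+\left(\frac{n-1}{2n-1}\right)^{n-1}}=1+O(1/n).$$
For arbitrary translates of a tetrahedron, the best bound was $\theta_T(S_3)\ge1+\sqrt2/1152$ [10]. Lian and Xue [12] proved $\theta_L(B_1^3)=9/8$.

For the Euclidean ball, Coxeter, Few and Rogers [3] proved in 1959 that $\theta_T(B_2^n)\ge(e^{-3/2}+o(1))n$. To my knowledge, no lower bound tending to infinity was known for simplices or cross-polytopes, even for lattice coverings.

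In the other direction, every convex body $K\subset\mathbb R^n$ satisfies
$$\theta_T(K)\le(1+o(1))\,n\log n,\qquad \theta_L(K)\le Cn\log n\,(\log\log n)^{10/3+o(1)}.\tag{2}$$
The first bound is due to Rogers [15]. The second is due to Li and Liu [11], and improves the bound $Cn^2$ of Ordentlich, Regev and Weiss [14].

### New results

**Theorem A.** For every $n\ge1$,
$$\theta_T(S_n)\ge\frac{n^n}{(n+1)^{n-1}}>\frac{n+1}{e}.$$

This improves the translative bound for tetrahedra to $27/16$, and improves the lattice bound of [6] in every dimension $n\ge4$.

**Theorem B.** Let $\psi:\mathbb R\to[0,\infty)$ be convex and of at most polynomial growth, with $\min\psi=0$ and $\psi(t)\to\infty$ as $|t|\to\infty$. Let $\alpha>0$. There is $c=c(\psi,\alpha)>0$ such that, for all $n$,
$$\theta_T\Big(\Big\{y\in\mathbb R^n:\sum\psi(y_i)\le\alpha n\Big\}\Big)\ge cn.$$
In particular, $\theta_T(B_p^n)\ge c_p\,n$ for $1\le p<\infty$.

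Together with (2), these theorems determine both covering densities of all these bodies up to a factor $(\log n)^{1+o(1)}$.

**Theorem C.** For every $\delta>0$ there is $c>0$ such that the following holds for all large $n$. Let $P\subset\mathbb R^n$ be a finite union of cosets of a lattice, and put $\theta=\operatorname{vol}S_n\cdot\operatorname{dens}P$. Then the proportion of space not covered by $P+S_n$ is at least
$$e^{-(1+\delta)\theta}-e^{-cn}.$$

Random lattices leave a proportion about $e^{-\theta}$ uncovered when $\theta=o(n)$ (see §6). So in that range the exponent is asymptotically sharp.

**Corollary 1 (Frobenius problem).** Every $a$ as above satisfies
$$\mathsf F(a)>\big(N!\,a_1\cdots a_N/e\big)^{1/(N-1)}.$$
Moreover, with $\gamma$ denoting Euler's constant,
$$e\mu_n=n+\tfrac32\log n+O(\log\log n),\qquad e\nu_n=n+\tfrac12\log(2\pi n)-\gamma+o(1).$$

The earlier bounds left the coefficient of $\log n$ in $e\mu_n$ anywhere between $1/2$ and $3/2$.

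Let $\vec M_n(k)$ be the largest order of an abelian group with $n$ generators in which every element is a sum of at most $k$ generators. Define $M_n(k)$ in the same way, also allowing inverses of generators.

**Corollary 2 (degree–diameter problem).** There is an absolute constant $C$ such that, for all $n,k\ge1$,
$$\vec M_n(k)\le \frac{e\,(k+n)^n}{(n+1)!},\qquad M_n(k)\le \frac{C\,(2k+n)^n}{(n+1)!}.$$
For $k$ large in terms of $n$, both bounds are sharp up to a factor $(\log n)^{1+o(1)}$.

The logarithmic gap between Theorems A and B and the upper bounds (2) remains open.

### Sources of the ideas

The proof of Theorem A adapts the weighting and shrinking argument that Bukh and Chao [2] used to find empty axis-parallel boxes.

The proof of Theorem B is inspired by the constrained random walks of discrepancy theory, particularly that of Lovett and Meka [13]. Jones and McPartlon [8] earlier used discrepancy methods to bound coverings of the sphere by large caps.

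Theorem C rests on Harris's inequality [7].

## 2. Simplices: proof of Theorem A

We show that a covering forces a weighted count of nearby points of $P$ to be large everywhere, and then average.

**Lemma 1.** Let $H\ge0$ be integrable with bounded support. If $\sum_{p\in P}H(x-p)\ge t$ for all $x\in\mathbb R^n$, then $\operatorname{dens}P\cdot\int H\ge t$.

*Proof.* Suppose $H$ vanishes outside $[-b,b]^n$. Integration over $x\in[-R+b,R-b]^n$ gives
$$t(2R-2b)^n\le|P\cap[-R,R]^n|\int H.$$
Divide by $(2R)^n$ and let $R\to\infty$. ∎

Let $P+S_n=\mathbb R^n$ and $t>0$. The barycentric coordinates of $S_n$ are
$$\lambda_0(y)=1-\sum_{i=1}^n y_i,\qquad \lambda_i(y)=y_i\quad(1\le i\le n).$$
Put $\beta_0=\lambda_0+t$, and $\beta_i=\lambda_i$ for $i\ge1$. Then $(1+t)S_n$ is the set where all the $\beta_i$ are nonnegative. Define
$$H(y)=\max\Big\{0,\ \min_{0\le i\le n}\beta_i(y)\Big\}.$$

We claim that $\sum_pH(x-p)\ge t$ for every $x$. Suppose this fails at some $x$. For each $p$ with $x-p\in(1+t)S_n$, choose an index $i(p)$ with $\beta_{i(p)}(x-p)=H(x-p)$. Put
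$$s_i=\sum_{p:\,i(p)=i}H(x-p).$$
Since $\sum s_i<t$, there are numbers $u_i>s_i\ge0$ with $u_0+\dots+u_n=t$. The point $x'=x-(u_1,\dots,u_n)$ satisfies
$$\lambda_i(x'-p)=\beta_i(x-p)-u_i\qquad(0\le i\le n,\ p\in P).$$
If $x-p\in(1+t)S_n$, the right side is negative for $i=i(p)$. Otherwise some $\beta_i(x-p)$ is already negative. Hence $x'\notin P+S_n$. This contradiction proves the claim.

For $0<s<(1+t)/(n+1)$, the set $\{H\ge s\}$ is a translate of $(1+t-(n+1)s)S_n$. Integrating its volume in $s$ gives
$$\int H=\frac{(1+t)^{n+1}}{(n+1)^2}\operatorname{vol}S_n.$$
By Lemma 1,
$$\operatorname{vol}S_n\cdot\operatorname{dens}P\ge\frac{(n+1)^2\,t}{(1+t)^{n+1}}.$$
Taking $t=1/n$ proves Theorem A. ∎

## 3. An avoidance principle

For Theorem B we need a different way to move a point out of all nearby translates. A centred random displacement increases the mean of a convex function. Proposition 3 turns this gain in the mean into a single displacement that works for many functions at once.

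Throughout, $Z$ is a standard normal variable and $\mathbf Z$ is a standard normal vector in $\mathbb R^n$.

Call $Y:\mathbb R^n\to\mathbb R$ **$r$-flat** if $Y(v)=\sum_i f_i(v_i)$, where each $f_i$ is convex and $\ell_i$-Lipschitz, and
$$\sum\ell_i^2\le1,\qquad\sum\ell_i^4\le1/r.$$
Define
$$w(u)=16\left(e^{-u/2}-1+u/2\right)\mathbf 1_{u<0},\qquad W(s,y)=\mathbb E\,w(y+\sqrt s\,Z).$$
The function $w$ is nonnegative, nonincreasing, convex and $C^1$, with $w''(u)=4e^{-u/2}\mathbf 1_{u<0}$ for $u\ne0$. Thus, for $s>0$, the function $W$ is smooth and nonnegative, and is nonincreasing and convex in $y$. Writing primes for derivatives in $y$, we have $\partial_sW=\frac12W''\ge0$.

**Lemma 2.** Let $g_j\in\mathbb R^n$ be finitely many vectors with $\sum_i g_{ji}^4\le1/r$. Let $t_j>0$ satisfy $\varepsilon:=r^{-1}\sum_j t_j^2\le1$. Then there is a positive definite matrix $\Sigma$ with
$$\Sigma\preceq(1+\varepsilon)I,\qquad \Sigma_{ii}\ge1\ \text{ for all }i,\qquad g_j^{\mathsf T}\Sigma g_j\le8/t_j\ \text{ for all }j.$$

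*Proof.* Write $g_j=b_j+e_j$, where $b_j$ keeps exactly those coordinates with $g_{ji}^2\le t_j/r$. Then
$$|e_j|^2\le (r/t_j)\sum_i g_{ji}^4\le1/t_j.$$
Let $M=I+\sum_jt_jb_jb_j^{\mathsf T}$. Then $M\succeq I$ and $M_{ii}\le1+\varepsilon$. By Cauchy–Schwarz, $(M^{-1})_{ii}\ge1/M_{ii}$.

Testing $M\succeq t_jb_jb_j^{\mathsf T}$ on the vector $M^{-1}b_j$ gives $b_j^{\mathsf T}M^{-1}b_j\le1/t_j$. Also $e_j^{\mathsf T}M^{-1}e_j\le1/t_j$. The triangle inequality now gives $g_j^{\mathsf T}M^{-1}g_j\le4/t_j$. Take $\Sigma=(1+\varepsilon)M^{-1}$. ∎

**Proposition 3.** Put $\kappa=10^{-8}$ and let $r,T>0$. Let $(Y_j)$ be a finite family of $r$-flat functions on $\mathbb R^n$, and put $m_j=\mathbb E\,Y_j(\sqrt T\,\mathbf Z)$. Suppose that
$$m_j\ge T/8+1\ \text{ for all }j,\qquad \sum_jW(T+20,m_j)\le\kappa r.$$
Then there is $v$ with $|v|^2\le6nT$ such that $Y_j(v)>0$ for all $j$.

*Proof.* **Step 1: a one-dimensional potential.** For $\tau\ge0$, put
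$$A=A(\tau)=e^{\tau/16},\qquad s(\tau)=\tau+20-16/A.$$
Then $\tau+4\le s(\tau)\le\tau+20$ and $ds/d\tau=1+1/A$. Completing the square gives
$$W''(s,y)=4e^{s/8-y/2}\Pr\big(y-s/2+\sqrt s\,Z<0\big).$$
If $s=s(\tau)$ and $y\le\tau/8+2$, the probability is at least $1/2$, so $W''\ge2e^{-1/2}A\ge A$. Since $W\ge0$ and $W'\le0$, Taylor's formula at $y+1$ gives
$$W(s,y)\ge\int_y^{y+1}(u-y)W''(s,u)\,du.$$
Consequently,
$$W''(s(\tau),y)\ge A\quad\text{and}\quad W(s(\tau),y)\ge A/2\qquad\text{for }y\le\tau/8+1.\tag{3}$$

Define a barrier by
$$\varphi(z)=\begin{cases}+\infty,&z\le0,\\ (1/z-1)^3,&0<z<1,\\ 0,&z\ge1.\end{cases}$$
On $(0,\infty)$ it is $C^2$, convex and nonincreasing. On $(0,1)$ we have
$$|\varphi'(z)|=\frac{3(1-z)^2}{z^4},\qquad z\varphi''(z)=\frac{6(1-z)(2-z)}{z^4}\le\frac{12(1-z)}{z^4}.$$
It follows that
$$\frac{z}{400}\varphi''(z)\le\frac14+\frac18|\varphi'(z)|\qquad(0<z<1).\tag{4}$$
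Indeed, the first term on the right suffices for $z\ge1/2$, and the second suffices for $z\le1/2$.

Put
$$F(\tau,y)=W(s(\tau),y)+A\varphi(z),\qquad\text{where } z=y-\tau/8.$$
For $z>0$ we have $F'\le0$ and
$$\partial_\tau F=\tfrac12(1+1/A)W''+\tfrac1{16}A\varphi+\tfrac18A|\varphi'|.$$
We claim that, for $\omega\ge0$,
$$\frac\omega2F''\le\partial_\tau F\quad\text{if}\quad
\begin{cases}z\ge1\text{ and }\omega\le1+1/A,\ \text{ or}\\ 0<z<1\text{ and }\omega\le z/200.\end{cases}\tag{5}$$
The first case is immediate. In the second case, (4) and (3) give
$$\frac\omega2F''\le\tfrac14W''+\tfrac14A+\tfrac18A|\varphi'|\le\tfrac12W''+\tfrac18A|\varphi'|\le\partial_\tau F.$$
Finally,
$$F\ge\frac{A}{8z^2}\qquad(0<z<1).\tag{6}$$
This follows from (3) when $z\ge1/2$, and from $\varphi(z)\ge(2z)^{-3}$ when $z\le1/2$.

**Step 2: a minimum principle.** Put
$$Y_j(\tau,v)=\mathbb E\,Y_j(v+\sqrt\tau\,\mathbf Z),\qquad \delta=\frac{\kappa r}{3nT},$$
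$$\Phi(\tau,v)=\sum_jF\big(\tau,Y_j(\tau,v)\big)+\delta\big(|v|^2+3n\tau\big).$$
The map $\Phi:[0,T]\times\mathbb R^n\to[0,\infty]$ is continuous and is at least $\delta|v|^2$. The hypotheses give $\Phi(T,0)\le2\kappa r$. So $\Phi$ attains its minimum at some point $(\tau,v)$, and there
$$\Phi(\tau,v)\le2\kappa r,\qquad |v|^2\le6nT,\qquad z_j:=Y_j(\tau,v)-\tau/8>0\ \text{ for all }j.$$
If $\tau=0$, we are done. Suppose that $\tau>0$.

Each $Y_j(\tau,\cdot)$ is smooth and $r$-flat. Its Hessian is diagonal with nonnegative entries, and $\partial_\tau Y_j=\frac12\sum_i\partial_i^2Y_j$. Its gradient $g_j$ at $v$ satisfies $|g_j|\le1$ and $\sum_ig_{ji}^4\le1/r$.

Apply Lemma 2 to the indices with $z_j<1$, taking $t_j=1600/z_j$. This is allowed because (6) gives
$$\varepsilon\le\frac{8\cdot1600^2}{rA}\,\Phi(\tau,v)\le\frac1A\le1.$$
For the resulting matrix $\Sigma$, put $\omega_j=g_j^{\mathsf T}\Sigma g_j$. Then $\omega_j\le1+1/A$ for all $j$, and $\omega_j\le z_j/200$ whenever $z_j<1$. Thus (5) applies to every $j$.

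The Hessian of $\Phi$ in $v$ is positive semidefinite at the minimum. Below, the derivatives of $F$ in the $j$th summand are evaluated at $(\tau,Y_j(\tau,v))$. Using $F'\le0$, $\Sigma_{ii}\ge1$ and $\operatorname{tr}\Sigma\le2n$, we get
$$\begin{aligned}
0\le\tfrac12\operatorname{tr}\big(\Sigma\nabla_v^2\Phi\big)
&=\sum_j\Big(\frac{\omega_j}2F''+\frac12F'\sum_i\Sigma_{ii}\,\partial_i^2Y_j\Big)+\delta\operatorname{tr}\Sigma\\
&\le\sum_j\big(\partial_\tau F+F'\,\partial_\tau Y_j\big)+2n\delta\\
&=\partial_\tau\Phi-n\delta .
\end{aligned}$$
So a small decrease of $\tau$ decreases $\Phi$, contradicting minimality. ∎

## 4. Proof of Theorem B

Let $K=\{y:\sum\psi(y_i)\le\alpha n\}$. Since $\theta_T(K)\ge1$, we may assume that $n$ is large. Positive constants $c,C$ depend only on $\psi$ and $\alpha$, and may change from line to line.

### Step 1: normalization and truncation

The mean of $\psi$ under the probability density proportional to $e^{-\beta\psi}$ is continuous in $\beta>0$. It tends to $\infty$ as $\beta\to0$, and to $0$ as $\beta\to\infty$. Multiplying $\psi$ and $\alpha$ by the same constant does not change $K$. So we may assume that $\psi$ has mean $\alpha$ under the density $e^{-\psi}/I_\psi$, where $I_\psi=\int e^{-\psi}$.

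Let $f$ agree with $\psi$ on $[-\log^2n,\log^2n]$, and continue it outside this interval along supporting lines at the endpoints. Write $f'$ for its right derivative. Then $f$ is convex, and uniformly in $n$,
$$c|t|-C\le f(t)\le\psi(t),\qquad |f'(t)|\le C(1+|t|)^C,\qquad |f'|\le\Lambda:=(\log n)^C.$$
Put
$$I_f=\int e^{-f},\qquad q=e^{-f}/I_f,\qquad J=\int(f')^2q.$$
We have $I_f=I_\psi+O(e^{-c\log^2n})$, so $I_f^n\le2I_\psi^n$. By dominated convergence, both $J$ and the variance of $f$ under $q$ tend to finite positive limits. The third absolute moment of $f$ under $q$ stays bounded.

Let $\mathbb P$ be the probability measure on $\mathbb R^n$ with density $\prod q(y_i)$. Let $V$ be Lebesgue measure divided by $\operatorname{vol}K$. Put
$$d(y)=\sum f(y_i)-\alpha n,$$
so that $K\subset\{d\le0\}$.

### Step 2: volume estimates

Under the product density $\prod_i \big(e^{-\psi(y_i)}/I_\psi\big)$, the Berry–Esseen theorem shows that the event $\alpha n-C\le\sum\psi(y_i)\le\alpha n$ has probability at least $c/\sqrt n$, provided $C$ is large enough. Hence $\operatorname{vol}K\ge cI_\psi^ne^{\alpha n}/\sqrt n$. It follows that, for measurable $E\subset\mathbb R^n$,
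$$V(E)\le C\sqrt n\int_Ee^{d(y)}\,\mathbb P(dy).\tag{7}$$
Berry–Esseen also gives $\mathbb P(u-1<d\le u)\le C/\sqrt n$ for every real $u$. Summing (7) over unit intervals yields
$$V(d\le u)\le Ce^u\qquad(u\in\mathbb R).\tag{8}$$
By integration over level sets, every nonincreasing function $h\ge0$ therefore satisfies
$$\int h(d(y))\,V(dy)\le C\int_{\mathbb R}h(u)e^u\,du.\tag{9}$$

### Step 3: local minorants

Set
$$T=4\log n,\qquad\rho=n^{-1/3},\qquad\eta^{-2}=nJ(1+1/T),\qquad\sigma=\eta\sqrt T.$$
For $t\in\mathbb R$, let $f_t(u)$ equal $f(t+u)$ for $|u|\le\rho$, and continue it affinely with slopes $f'(t\pm\rho)$. Then $f_t$ is convex, $f_t(u)\le f(t+u)$ for all $u$, and $f_t$ has Lipschitz constant
$$\ell(t)=\max\{|f'(t-\rho)|,|f'(t+\rho)|\}\le\Lambda.$$
Put $\chi(t)=\mathbb Ef_t(\sigma Z)-f(t)$, so that $0\le\chi\le\Lambda\sigma$. We claim that
$$\int\ell^2q\le J+C\Lambda^2\rho,\qquad\int\ell^4q\le C_1,\qquad n\int\chi q\ge\frac T2-1,\tag{10}$$
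for a constant $C_1$.

For the first estimate, use
$$\ell(t)^2-f'(t)^2\le2\Lambda\big(f'(t+\rho)-f'(t-\rho)\big).$$
The bracket is nonnegative with integral at most $4\Lambda\rho$, and $q\le C$. The second estimate follows from the uniform bounds in Step 1.

For the third estimate, integration by parts gives $\int q\,df'=J$, where $df'$ is the Stieltjes measure of $f'$. For $0\le u\le\rho$,
$$f(t+u)-f(t)-uf'(t)=\int_{(t,t+u]}(t+u-x)\,df'(x).$$
Also $q(t)\ge e^{-\Lambda\rho}q(x)$ whenever $|x-t|\le\rho$. Fubini's theorem, and the same argument for negative $u$, give
$$\int\big(f(t+u)-f(t)-uf'(t)\big)q(t)\,dt\ge\tfrac12e^{-\Lambda\rho}Ju^2\qquad(|u|\le\rho).$$
Since $f_t(u)-f(t)-uf'(t)\ge0$ for all $u$, and $\mathbb EZ=0$, we obtain
$$n\int\chi q\ge\tfrac12\,nJ\sigma^2\,e^{-\Lambda\rho}\,\mathbb E\big[Z^2\mathbf 1_{|Z|\le\rho/\sigma}\big].$$
Here $nJ\sigma^2\ge T-1$, and the last two factors are $1-O(n^{-1/4})$. This proves (10).

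Call $y\in\mathbb R^n$ *regular* if
$$\sum\ell(y_i)^2\le\eta^{-2},\qquad\sum\ell(y_i)^4\le(C_1+1)n,\qquad\sum\chi(y_i)\ge T/2-2.$$
By (10) and Hoeffding's inequality, each of the first two conditions fails with $\mathbb P$-probability at most $\exp(-n/(\log n)^C)$. For the third, apply the multiplicative Chernoff bound with relative deviation $2/T$ to the variables $\chi(y_i)\in[0,\Lambda\sigma]$. The failure probability is at most
$$\exp\big(-c/(T\Lambda\sigma)\big)\le\exp\big(-\sqrt n/(\log n)^C\big).$$
Thus
$$\mathbb P(y\text{ is irregular})\le e^{-n^{1/3}}.\tag{11}$$

Let $D=\max\{1,\eta\sqrt n\,\Lambda\}\le(\log n)^C$. For regular $y$, define
$$Y_y(v)=\sum_if_{y_i}(\eta v_i)-\alpha n.$$
For irregular $y$, define $Y_y$ by the same expression divided by $D$.

Every $Y_y$ is $r$-flat with $r=c_1n$, for a suitable constant $c_1\in(0,1]$. For regular $y$ this follows from the first two regularity conditions. For irregular $y$, every coordinate Lipschitz constant is at most $n^{-1/2}$. In both cases,
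$$Y_y(v)>0\ \Longrightarrow\ y+\eta v\notin K.\tag{12}$$
The mean $m(y)=\mathbb E\,Y_y(\sqrt T\,\mathbf Z)$ satisfies
$$m(y)\ge\begin{cases}d(y)+T/2-2,&y\text{ regular},\\ d(y)/D,&y\text{ irregular}.\end{cases}\tag{13}$$

### Step 4: the weight function

Let $E$ consist of the regular $y$ with $d(y)\le3-3T/8$ and the irregular $y$ with $d(y)\le n^{1/4}$. By (13), $m(y)\ge T/8+1$ outside $E$. By (7), (8) and (11),
$$V(E)\le Ce^{-3T/8}+C\sqrt n\,e^{n^{1/4}-n^{1/3}}\le Cn^{-3/2}.\tag{14}$$
Put $\Omega=K+\eta\sqrt{6nT}\,B_2^n$, and define
$$H(y)=\begin{cases}\kappa r,&y\in\Omega\cap E,\\ W(T+20,m(y)),&y\in\Omega\setminus E,\\ 0,&y\notin\Omega.\end{cases}$$

Suppose that $P+K=\mathbb R^n$. We claim that
$$\sum_{p\in P}H(x-p)\ge\kappa r\qquad\text{for every }x.\tag{15}$$
If this fails at $x$, then no $x-p$ lies in $\Omega\cap E$. Proposition 3 then applies to the finite family of functions $Y_{x-p}$ with $x-p\in\Omega$. Let $v$ be the vector it provides. By (12), $x+\eta v\notin p+K$ for these $p$. The same holds for all other $p$, because $|v|\le\sqrt{6nT}$. So $x+\eta v$ is uncovered, a contradiction.

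It remains to show that $\int H\,dV\le C$. By (14), the set $E$ contributes $o(1)$.

By (13) and (9), the regular points outside $E$ contribute at most
$$C\int_{\mathbb R} W(T+20,\,u+T/2-2)\,e^u\,du=Ce^{12}\int_{\mathbb R} w(u)e^u\,du.$$
Here we used the identity $\int W(s,u+b)e^u\,du=e^{s/2-b}\int w(u)e^u\,du$. The last integral is finite because $w(u)\le16e^{-u/2}\mathbf 1_{u<0}$.

For the irregular points, the inequality $w(u)\le16e^{-2Du}$ gives
$$W(T+20,d/D)\le16\exp\big(2D^2(T+20)-2d\big).$$
Apply (9) with $h(u)=\exp(-2\max\{u,n^{1/4}\})$. The irregular points outside $E$ then contribute at most
$$C\exp\big(2D^2(T+20)-n^{1/4}\big)=o(1).$$

Hence $\int H(y)\,dy\le C\operatorname{vol}K$. By (15) and Lemma 1,
$$\operatorname{vol}K\cdot\operatorname{dens}P\ge\kappa r/C\ge cn.\qquad∎$$

## 5. Partial coverings: proof of Theorem C

For $\xi=(\xi_0,\dots,\xi_n)$, put
$$S(\xi)=\{y:\lambda_i(y)+\xi_i\ge0\text{ for }0\le i\le n\}.$$
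This is a translate of $(1+\sum\xi_i)S_n$ when $1+\sum\xi_i\ge0$, and is empty otherwise. Hence
$$\operatorname{vol}S(\xi)\le e^{n\sum\xi_i}\operatorname{vol}S_n.\tag{16}$$
Let $U(\xi)$ be the proportion of space not covered by $P+S(\xi)$. We must bound $U(0)$ from below.

Choose $b>0$ so large that $\zeta(1+b)e^{1/b}<1+\delta$, where $\zeta$ is the Riemann zeta function. Let $E_0,\dots,E_n$ be independent exponential variables of mean $1$. The variables $X_i=\log E_i+\gamma$ have mean zero and a finite moment generating function near zero. Take
$$\xi_i=\frac{b}{n(n+1)}\big(X_i+b^{-2}\big).$$
Then, as $n\to\infty$,
$$\mathbb E\,e^{n\sum\xi_i}=e^{1/b}(1+o(1)),\qquad\Pr\Big(\sum\xi_i<0\Big)\le e^{-cn},\tag{17}$$
where the second estimate is Chernoff's bound and $c=c(b)>0$. If $\sum\xi_i\ge0$, then $S(\xi)$ contains a translate of $S_n$, so $U(\xi)\le U(0)$. Therefore
$$U(0)\ge\mathbb E\,U(\xi)-e^{-cn}.\tag{18}$$

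Put $\pi(y)=\Pr(y\in S(\xi))$. Each event $x-p\notin S(\xi)$ is decreasing in the independent variables $\xi_i$. Harris's inequality says that such events are positively correlated. Applying it to finite subsets of $P$ and passing to the limit gives
$$\Pr\big(x\notin P+S(\xi)\big)\ge\prod_{p\in P}\big(1-\pi(x-p)\big)=\exp\Big(-\sum_{p\in P}\sum_{k\ge1}\frac{\pi(x-p)^k}{k}\Big).$$
Average over $x$ in a period cell. Jensen's inequality gives
$$\mathbb E\,U(\xi)\ge\exp\Big(-\operatorname{dens}P\,\sum_{k\ge1}\frac1k\int\pi^k\Big).\tag{19}$$

Now $\pi(y)^k=\Pr(y\in S(\xi^*))$, where $\xi^*$ is the coordinatewise minimum of $k$ independent copies of $\xi$. The minimum of $k$ independent copies of $E_i$ has the law of $E_i/k$. So $n\sum\xi_i^*$ has the law of $n\sum\xi_i-b\log k$. By (16) and (17),
$$\int\pi^k=\mathbb E\operatorname{vol}S(\xi^*)\le k^{-b}e^{1/b}(1+o(1))\operatorname{vol}S_n,$$
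uniformly in $k$. For large $n$, the right side of (19) is therefore at least $e^{-(1+\delta)\theta}$. Together with (18), this proves the theorem. ∎

## 6. Proofs of the corollaries

### Corollary 1: the Frobenius number

Theorem A and (1) give $\mu_n^n>(n+1)!/e$, which is the stated inequality. By (1), (2) and Stirling's formula,
$$e\mu_n=n+\tfrac12\log(2\pi n)+\log\theta_L(S_n)+o(1).$$
Theorem A and (2) give
$$\log n-1\le\log\theta_L(S_n)\le\log n+(1+o(1))\log\log n.$$
The expansion of $\mu_n$ follows.

### Corollary 1: the number of gaps

For a lattice $L$, let $U_L(s)$ be the proportion of space not covered by $L+sS_n$. Put
$$Q(L)=\int_0^\infty U_L(s)\,ds.$$
This is the mean over $\mathbb R^n/L$ of $h_L(x)=\min\{s\ge0:x\in L+sS_n\}$. For each $s$, the quantity $U_L(s)$ is continuous in $L$, and it vanishes for large $s$, locally uniformly in $L$. So $Q$ is continuous.

As in Kannan's approach [9], consider the lattice
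$$L(a)=\Big\{(a_1z_1,\dots,a_nz_n):z\in\mathbb Z^n,\ \sum_{i\le n}a_iz_i\equiv0\pmod{a_N}\Big\},$$
which has determinant $a_1\cdots a_N$. For $0\le j<a_N$, let $b_j$ be the least nonnegative integer combination of the $a_i$ that is congruent to $j$ modulo $a_N$. This residue class contains $(b_j-j)/a_N$ gaps.

If $x_i=a_i(z_i+u_i)$ with $z\in\mathbb Z^n$ and $u\in[0,1)^n$, then
$$h_{L(a)}(x)=b_j+\sum_{i\le n}a_iu_i,\qquad\text{where }j\equiv\sum_{i\le n} a_iz_i\pmod{a_N}.$$
Averaging over $j$ and $u$ gives $Q(L(a))=\mathsf G(a)$.

By Schinzel's approximation theorem [1, Theorem 1.2], the lattices $L(a)$, rescaled to determinant $1$, are dense among lattices of determinant $1$. Hence
$$\nu_n=\inf_{\det L=1}Q(L).$$
Put
$$R_n=\int_0^\infty e^{-s^n/n!}\,ds=\Gamma(1+1/n)(n!)^{1/n}=\frac{n+\frac12\log(2\pi n)-\gamma}{e}+o(1).$$
We show that $\nu_n=R_n+o(1)$.

For each $\delta>0$, Theorem C gives, uniformly over lattices of determinant $1$,
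$$Q(L)\ge\int_0^n\big(e^{-(1+\delta)s^n/n!}-e^{-cn}\big)\,ds=(1+\delta)^{-1/n}R_n-o(1)\ge R_n-\delta-o(1).$$

For the upper bound we use the Rogers–Schmidt theorem, as stated in [14, Theorem 2.3]. Put $\eta_n=\frac n4\log\frac{27}{16}-3\log n$. For a Borel set of volume $\theta\le\eta_n$, its translates by a Haar-random lattice of determinant $1$ leave an expected proportion $e^{-\theta}+O(e^{-\eta_n})$ uncovered.

Define $s_0\le n$ by $s_0^n/n!=\sqrt n$. By averaging, some lattice $L$ of determinant $1$ satisfies
$$\int_0^{s_0}U_L(s)\,ds+3n\,U_L(s_0)\le R_n+o(1).$$
In particular, $U_L(s_0)<1/2$ for large $n$. A subset of the torus of measure greater than $1/2$ has the whole torus as its sumset, so $U_L(2s_0)=0$. Thus
$$Q(L)\le\int_0^{s_0}U_L(s)\,ds+s_0U_L(s_0)\le R_n+o(1).\qquad∎$$

### Corollary 2

Write the group as $\mathbb Z^n/L$, with the standard basis vectors as generators. In the directed case, rounding coordinates down shows that $L+(k+n)S_n=\mathbb R^n$. In the undirected case, rounding to the nearest integers shows that $L+(k+n/2)B_1^n=\mathbb R^n$. Therefore
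$$\vec M_n(k)\le\frac{(k+n)^n}{n!\,\theta_L(S_n)},\qquad M_n(k)\le\frac{(2k+n)^n}{n!\,\theta_L(B_1^n)}.$$
Theorems A and B now give the stated bounds. Dougherty and Faber [4] showed that both displayed inequalities are asymptotic equalities for fixed $n$ as $k\to\infty$. The sharpness statement then follows from (2). ∎

## References

1. I. Aliev, P. M. Gruber, *An optimal lower bound for the Frobenius problem*, J. Number Theory 123 (2007).
2. B. Bukh, T.-W. Chao, *Empty axis-parallel boxes*, Int. Math. Res. Not. (2022).
3. H. S. M. Coxeter, L. Few, C. A. Rogers, *Covering space with equal spheres*, Mathematika 6 (1959).
4. R. Dougherty, V. Faber, *The degree-diameter problem for several varieties of Cayley graphs I: the abelian case*, SIAM J. Discrete Math. 17 (2004).
5. I. Fáry, *Sur la densité des réseaux de domaines convexes*, Bull. Soc. Math. France 78 (1950).
6. M. Fu, F. Xue, C. Zong, *Lower bounds on lattice covering densities of simplices*, SIAM J. Discrete Math. (2023); arXiv:2202.06025.
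7. T. E. Harris, *A lower bound for the critical probability in a certain percolation process*, Proc. Cambridge Philos. Soc. 56 (1960).
8. C. Jones, M. McPartlon, *Spherical discrepancy minimization and algorithmic lower bounds for covering the sphere*, SODA 2020.
9. R. Kannan, *Lattice translates of a polytope and the Frobenius problem*, Combinatorica 12 (1992).
10. Y. Li, M. Fu, Y. Zhang, *Lower bound on translative covering density of tetrahedra*, arXiv:2206.13252.
11. H. Li, X. Liu, *Nearly sharp bounds for lattice coverings by convex bodies*, arXiv:2607.28429.
12. Y. Lian, F. Xue, *The lattice covering density of the regular octahedron*, arXiv:2609.23210.
13. S. Lovett, R. Meka, *Constructive discrepancy minimization by walking on the edges*, SIAM J. Comput. 44 (2015).
14. O. Ordentlich, O. Regev, B. Weiss, *New bounds on the density of lattice coverings*, J. Amer. Math. Soc. 35 (2022).
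15. C. A. Rogers, *A note on coverings*, Mathematika 4 (1957).
16. Ö. Rödseth, *An upper bound for the $h$-range of the postage stamp problem*, Acta Arith. 54 (1990).
17. F. Xue, *A criterion for lattice coverings and the lattice covering density of a tetrahedron*, arXiv:2611.40050.
18. F. Xue, C. Zong, *On lattice coverings by simplices*, arXiv:1502.04508.
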